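\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\db{\bar\partial}
\def\cL{\mathcal L}
\def\cR{\mathcal R}
\def\m{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\title{Finite cyclicity of arbitrary open period annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a relatively compact open period annulus of a real analytic vector field on a surface has finite cyclicity in every analytic deformation. Nothing is assumed about the singular points on its boundary. This answers a question of Gavrilov and Novikov, who treated Hamiltonian and generic Darbouxian fields. The main step is that the Taylor coefficients, with respect to the parameters, of the return map of an elementary polycycle generate a Hardy field.
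\end{abstract}

\section{Statement of the result}

Let $X_\lambda$, $\lambda\in(\R^d,0)$, be an analytic family of vector fields on a real analytic surface without boundary. By an open period annulus of $X_0$ we mean an open set $\Pi$, analytically isomorphic to $S^1\times(0,1)$, in which the circles are periodic orbits. The cyclicity of a compact invariant set of $X_0$ is the least $N$ such that some neighborhood of the set contains at most $N$ limit cycles of $X_\lambda$ for all small $\lambda$. The cyclicity $Cycl(\Pi,X_\lambda)$ is the supremum of the cyclicities of the compact invariant subsets of $\Pi$.

\begin{theorem}\label{main}
If $\Pi$ is relatively compact, then $Cycl(\Pi,X_\lambda)$ is finite.
\end{theorem}

The boundary of $\Pi$ may contain non-linearizable saddles, saddle-nodes, degenerate singular points and curves of singular points. After blowing up, all these cases take the following form.

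\begin{definition}
An \emph{elementary polycycle} $\Gamma$ of an analytic foliation is a polycycle with a return map on one side, whose vertices are hyperbolic saddles or saddle-nodes (isolated singular points with exactly one zero eigenvalue). Vertices and edges may repeat, and a closed leaf is allowed.

A deformation of the foliation is \emph{prepared} if near each point of $\Gamma$ it is generated by an analytic family $eX+Y_\lambda$ with $Y_0=0$. Here $X$ generates the foliation and has isolated zeros, and $e$ is a unit times a product of powers of the equations of analytic invariant curves of $X$ through the point.
\end{definition}

Let $z\ge0$ be an analytic coordinate on a half-transversal to $\Gamma$. For each small $z>0$ the return map of a prepared deformation is analytic at $\lambda=0$, and we write $P(z,\lambda)=\sum_\alpha P_\alpha(z)\lambda^\alpha$.

\begin{theorem}\label{hardy}
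For a prepared deformation of an elementary polycycle, every polynomial in $z$ and finitely many derivatives $P_\alpha^{(r)}(z)$ either vanishes identically or has no zeros near $z=0$. In other words, these germs generate a Hardy field.
\end{theorem}

Gavrilov and Novikov \cite{GN} proved Theorem~\ref{main} when $X_0$ has an analytic first integral with isolated critical points, and when all singular points near $\bar\Pi$ are linearizable saddles. They left the general case as an open question. It is a part of Roussarie's finite cyclicity conjecture \cite{R}. That conjecture also concerns the closed annulus $\bar\Pi$, which we do not treat. Polycycles with only hyperbolic vertices are the subject of Mourtada's preprint \cite{M}. The recent manuscript \cite{O} asserts a uniform bound for the number of limit cycles of planar polynomial fields of given degree. This statement covers polynomial families, but not general analytic ones.

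Hardy fields containing the transition maps of hyperbolic saddles were constructed in \cite{S,GKS}. For the polynomial $P_0(z)-z$, Theorem~\ref{hardy} is the non-accumulation theorem of \'Ecalle \cite{E} and Ilyashenko \cite{I}; see \cite{Y} for a difficulty in the latter proof. We use neither that theorem nor the results of \cite{M,O}.

The method has several sources. The use of Phragm\'en--Lindel\"of estimates for functions holomorphic up to very small errors goes back to Ilyashenko's cochains, which we replace by smooth extensions in the manner of Dyn'kin \cite{Dy}. Our scales are analytic versions of van der Hoeven's transbases \cite{H}. The second half of the proof of Lemma~\ref{step} is a form of the relative Watson lemma \cite{MaR}. The closest work is \cite{O}, where ordered scales, nested domains, lateral determinations, smooth interpolation and Cauchy corrections already appear, in several variables. Here one variable suffices, and asymptotic expansions are required on the real axis only.

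The proof follows the scheme
$$\{\text{Theorem \ref{lead} + Propositions \ref{subst}, \ref{trans}}\}\Rightarrow\text{Theorem \ref{hardy}},$$
$$\{\text{Theorem \ref{hardy} + Propositions \ref{reduce}, \ref{blow}}\}\Rightarrow\text{Theorem \ref{main}}.$$
Sections \ref{s2} and \ref{s3} give the second implication. In section \ref{s4} we construct rings of non-oscillating germs. Their closure properties are established in section \ref{s5} and applied to transition maps in section \ref{s6}.

\section{Cyclicity and the Taylor coefficients of the return map}\label{s2}

Let $\delta(z,\lambda)=P(z,\lambda)-z$ be the displacement function on a cross-section $(0,1)$ of $\Pi$. The Bautin ideal $\mathcal I\subset\R\{\lambda\}$ is generated by the Taylor coefficients of $\delta(\cdot,\lambda)$ at a point. We may assume $\mathcal I\ne0$. Let $\mathcal M$ be the maximal ideal, and let $\varphi_1,\dots,\varphi_p$ be a minimal system of generators of $\mathcal I$.

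\begin{proposition}[Roussarie \cite{R}; see {\cite[Proposition 1]{GN}}]
The ideal $\mathcal I$ is independent of the point. Near each compact set $[a,b]\times\{0\}$ one has $\delta=\sum\varphi_i(\lambda)h_i(z,\lambda)$, where the $h_i$ are analytic and the $h_i(\cdot,0)$ are linearly independent.
\end{proposition}

The numbers $M_i(z)=h_i(z,0)$ are the coordinates of $\delta(z,\cdot)$ in $\mathcal I/\mathcal{MI}$, so the $M_i$ are well defined on $(0,1)$. A change of cross-section conjugates $P$ by an analytic family of diffeomorphisms. It therefore reparameterizes the $M_i$ and multiplies them by a common non-vanishing function.

\begin{proposition}\label{reduce}
Suppose that near each end of $\Pi$ there is a cross-section for which the conclusion of Theorem~\ref{hardy} holds. Then $Cycl(\Pi,X_\lambda)<\infty$.
\end{proposition}

\begin{proof}
By the Artin--Rees lemma, $\mathcal I\cap\mathcal M^n\subset\mathcal{MI}$ for some $n$. Hence each $M_i$ is a linear combination, with constant coefficients, of the $P_\alpha$ with $0<|\alpha|<n$. The Wronskians of $M_1,\dots,M_i$, $i\le p$, are not identically zero, so they have no zeros near the ends. A non-trivial combination of the $M_i$ thus has at most $p-1$ zeros, with multiplicity, in a fixed neighborhood of each end. On the remaining compact interval the number of zeros is uniformly bounded, by Hurwitz's theorem and compactness of the unit sphere. Let $N$ be the resulting bound on $(0,1)$.

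Suppose that $\delta(\cdot,\lambda)$ has more than $N$ isolated zeros in some $[a,b]$ along a sequence $\lambda\to0$. A subsequence of $\delta/\|\varphi(\lambda)\|$ converges, in a complex neighborhood of $[a,b]$, to a non-trivial combination of the $M_i$. This contradicts Hurwitz's theorem.
\end{proof}

\section{Reduction to the case of an elementary polycycle}\label{s3}

\begin{proposition}\label{blow}
After finitely many blow-ups at points outside $\Pi$, the orbits near each end of $\Pi$ follow an elementary polycycle along which the deformation is prepared.
\end{proposition}

\begin{proof}
After any such blow-ups the family is locally generated by $eX+Y_\lambda$, where $X$ has isolated zeros, $Y_0=0$, and $e\neq0$ on $\Pi$. By the desingularization theorem \cite[\S8]{IY} we may assume that the foliation defined by $X$ has only elementary singular points near $\bar\Pi$. We blow up once more those with non-real eigenvalues. There remain finitely many nodes, saddles and saddle-nodes.

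Let $f:\Pi\to(0,1)$ be the projection, and put $\Gamma=\bigcap_{\varepsilon>0}\overline{\{f<\varepsilon\}}$. This set is compact, connected and invariant. It is not a point, since there are no closed orbits in small neighborhoods of the singular points.

A compact transversal meets $\Pi$ in finitely many intervals. Indeed, $f$ is monotone on each interval. An interval containing no endpoint of the transversal must therefore cross the orbit $\{f=1/2\}$, and there are only finitely many such crossings. Consequently each regular point of $\Gamma$ is the end of a half-transversal contained in $\Pi$, and $\Gamma$ meets each compact transversal in a finite set. So a leaf in $\Gamma$ is closed or joins two singular points.

Follow such a leaf together with the adjacent band of periodic orbits. These orbits do not tend to a singular point. Hence they cross a hyperbolic sector and leave along its other side, which again lies in $\Gamma$. There are finitely many sectors and the process is reversible, so we return to the initial half-transversal. Thus $\Gamma$ is an elementary polycycle.

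At a vertex, multiply $e$ by the equations of the two formal separatrices, and blow up until the product has normal crossings at all real points. Blowing up a regular point, a saddle or a saddle-node gives an invariant exceptional curve carrying only saddles and saddle-nodes. At each new singular point both separatrices belong to the total transform, so $e$ has no other factors. A divergent separatrix cannot be a factor of the convergent series $e$. At a regular point of the new $\Gamma$ on the exceptional curve, an extra factor would define a transversal meeting $\Pi$, whereas $e\ne0$ on $\Pi$. So the deformation is now prepared over a neighborhood of the old vertices.

On the remaining compact arcs the condition fails at finitely many points. We treat them in the same way, using the leaf instead of the separatrices. The other end of $\Pi$ is handled likewise.
\end{proof}

\section{Non-oscillation in the rings attached to a scale}\label{s4}

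\subsection{Scales and extensions}

A germ now means a smooth complex-valued germ at $t=+\infty$ on the real axis. The words ``on $\R$'' refer to large real $t$, and $f\ll g$ means $f/g\to0$ on $\R$. In estimates, $c$ and $C$ denote positive constants which may change.

Put $Z_m=t$, $Z_{m+1}=\sqrt t$ and $\Omega_{m+1}(N)=\{|t|>N,\ |\arg t|<3\pi/4\}$. For $j=m,\dots,1$ let $Z_j$ be a smooth function on $\Omega_{j+1}(N)$, $N$ large, such that
\begin{itemize}
\item[(S1)] $\Re Z_j\to+\infty$ and $\Im Z_j\to0$ on $\R$, and $Z_j/Z_{j+1}\to\infty$ as $t\to\infty$ in $\Omega_{j+1}(N)$.
\end{itemize}
Define $\Omega_j(N)$ and $\Sigma_{j+1}(N)$ as the components, containing all large reals, of the following subsets of $\Omega_{j+1}(N)$ respectively:
$$\{\Re Z_j>N\Re Z_{j+1}\},\qquad\{-\pi/8<\arg Z_j<2\pi/3\}.$$
These sets decrease as $N$ grows. ``On $\Omega_j$'' means on $\Omega_j(N)$ for some $N$, and likewise for $\Sigma_j$.

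\begin{definition}
For $j\le m$, a \emph{$j$-extension} of a germ $f$ is a smooth function $F$ on $\Omega_j$, equal to $f$ on $\R$, such that for every partial derivative $\partial^\beta$, $|\beta|\ge0$,
\begin{itemize}
\item[(E1)] $\partial^\beta F=O(e^{C\Re Z_j})$ on $\Omega_j$;
\item[(E2)] $\partial^\beta\db F=O(e^{-c|Z_{j-1}|})$ on $\Omega_j$;
\item[(E3)] $\partial^\beta\db F=O(e^{-n|Z_{j-1}|})$ on $\Sigma_j$, for every $n$.
\end{itemize}
The constants may depend on $\beta$. For $j=1$, (E2) and (E3) are replaced by $\db F=0$.
\end{definition}

Let $K_{m+1}$ be the field of convergent Puiseux series in $1/t$, each being its own $(m+1)$-extension. For $i\le m$, let $K_i$ consist of the germs which have a $j$-extension for \emph{every} $j\le i$, and an expansion
\begin{equation}\label{exp}
f\sim\sum_\nu f_\nu e^{-\nu Z_i},\qquad f_\nu\in K_{i+1}.
\end{equation}
This means that for every $n$ only finitely many of the real exponents $\nu$ are $\le n$, and $f-\sum_{\nu\le n}f_\nu e^{-\nu Z_i}=O(e^{-nZ_i})$ on $\R$. We call $(Z_1,\dots,Z_m)$ a \emph{scale} if, in addition to (S1),
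\begin{itemize}
\item[(S2)] the germ of $Z_j$ lies in $K_{j+1}$, and the function $Z_j$ is a $(j+1)$-extension of it.
\end{itemize}

By (S1), sums, products and derivatives $\partial/\partial\Re t$ of $j$-extensions are $j$-extensions. Thus $K_{m+1}\subset\dots\subset K_1$ are rings. They are differential rings. Indeed, elements of $K_{i+1}$ and their derivatives are $O(e^{\varepsilon Z_i})$ on $\R$ for all $\varepsilon>0$. So the second derivative of the $n$-th remainder in \eqref{exp} is $O(e^{CZ_i})$, with $C$ independent of $n$. Taylor's formula with step $|e^{-nZ_i/2}|$ then bounds its first derivative by $O(e^{(C-n/2)Z_i})$.

A \emph{$j$-monomial} is a function $\m=t^a\exp\sum_{l=j}^m\nu_lZ_l$ with $a\in\mathbb Q$, $\nu_l\in\R$. Its argument tends to $0$ on $\R$. If $\m\ne1$, it tends to $0$ or $\infty$ in $\Omega_j$, according to the sign of the first non-zero number among $\nu_j,\dots,\nu_m,a$.

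\begin{theorem}\label{lead}
For every non-zero $f\in K_j$ there are $b\in\C^*$ and a $j$-monomial $\m$ such that every $j$-extension $F$ of $f$ satisfies $F/\m\to b$ as $t\to\infty$ in $\Omega_j$.
\end{theorem}

Call $f$ \emph{$j$-flat} if $f=O(e^{-nZ_j})$ on $\R$ for all $n$; for $j=m+1$ this shall mean $f=0$. We first prove, by descending induction, the statement
\begin{itemize}
\item[(T$_j$)] The conclusion of Theorem~\ref{lead} holds if $f\in K_j$ is not $j$-flat. If $f$ is $j$-flat, its $j$-extensions are $O(e^{-n\Re Z_j})$ on $\Omega_j$ for each $n$.
\end{itemize}
The case $j=m+1$ is clear.

\subsection{A Phragm\'en--Lindel\"of lemma}

Let $H\subset\Omega_{m+1}(1)$ be an open set containing all large reals, and let $W$ be smooth near $\bar H$. We call $(H,W)$ \emph{admissible} if, for some $R>0$,
\begin{itemize}
\item $\Re W>R$ in $H$ and $\Re W=R$ on $\partial H$;
\item $|W|\ge c|t|$ and $\db W=O(|t|^{-3})$;
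\item $\arg W\ge-\pi/4$ where $\Im t\ge0$, and $\arg W\le\pi/4$ where $\Im t\le0$.
\end{itemize}

\begin{lemma}\label{PL}
Let $(H,W)$ be admissible and let $G$ be locally Lipschitz on $\bar H$.

(i) If $G=O(e^{C|W|})$ and $G$ is bounded on $\R$, then, with an absolute constant $C_0$,
$$\sup_H|G|\le\sup_{\partial H}|G|+C_0\sup_H|t^3\db G|.$$

(ii) Let $G$ be bounded, and $O(e^{-n|W|})$ on $\R$ for all $n$. Suppose that $\db G=O(e^{-Q})$, where $Q/|W|\to+\infty$. Then for large real $t$
$$|G(t)|\le e^{-\mu|W(t)|/10},\qquad\mu=\inf\{Q/|W|:\ \Re W\ge\tfrac12\Re W(t)\}.$$
If moreover $G$ is holomorphic, then $G=0$ on $\R$.
\end{lemma}

\begin{proof}
The Cauchy transform of a function $a$ on $H$ is continuous, is bounded by $C\sup|t^3a|$, and has $\db$-derivative $a$. Subtracting such transforms, we obtain a holomorphic $\tilde W=W+O(1)$, and in (i) we may assume $G$ holomorphic and bounded on $\partial H$. After adding a constant, $\tilde W$ has positive real part and obeys the same bounds on its argument as $W$.

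(i) In $H\cap\{\pm\Im t>0\}$ the real part of $B=(e^{\mp i\pi/8}\tilde W)^{6/5}$ is at least $c|W|^{6/5}$. The maximum principle for $Ge^{-\varepsilon B}$, $\varepsilon\to0$, shows that $G$ is bounded. Now apply the maximum principle to $Gt^{-\varepsilon}$ in $H$.

(ii) Put $x=\Re W(t)\ge|W(t)|/\sqrt2$. Apply (i) to $Ge^{\mu\tilde W/2}$ on $\{\Re W>x/2\}$, where its $\db$-derivative is at most $e^{-Q/2+O(\mu)}$ in modulus. This gives $|G(t)|\le e^{-\mu x/4+O(\mu)}$. If $G$ is holomorphic, $\mu$ can be taken arbitrarily large.
\end{proof}

\subsection{The shape of the domains}

Fix $j\le m$. Assume (T$_l$) and the lemmas below for all indices $l>j$.

A \emph{quotient} is a fraction $f/g$ with $f,g\in K_{j+1}$ and $g$ not $(j+1)$-flat, extended to $\Omega_{j+1}$ by means of $(j+1)$-extensions. Quotients form a differential ring, and their $\db$-derivatives are $O(e^{-c|Z_j|})$. By (T$_{j+1}$), \emph{every quotient has a limit in $\C\cup\{\infty\}$, which is the same on $\R$ and in $\Omega_{j+1}$.}

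A quotient which is not $(j+1)$-flat is invertible, and its argument converges on $\R$. This applies to any quotient $b$ whose integral on $\R$ diverges. For such $b$ and any quotient $a$ we therefore have l'H\^opital's rule $\lim\int a/\int b=\lim a/b$. Moreover $\arg b\to0$ if $\Re\int b\to+\infty$ and $\Im\int b$ is bounded. In particular $|Z_j|$ and $|Z_j/Z_{j+1}|$ increase strictly on $\R$.

Put $s=\log Z_j$ and write $g_s=g'Z_j/Z_j'$. Define the quotient
$$v=\bigl(\log(Z_j/Z_{j+1})\bigr)_s,$$
and for large real $\tau$ put $\kappa=|v(\tau)|$.

\begin{lemma}\label{arcs}
As $\tau\to\infty$ we have $\kappa\le1+o(1)$ and $\kappa|Z_{j+1}(\tau)|\to\infty$. Through $\tau$ passes an arc on which
$$Z_j=|Z_j(\tau)|e^{i\theta},\qquad|\theta|\le\pi/2+\kappa/2.$$
For each $N$, the arcs with large $\tau$ lie in $\Omega_{j+1}(N)$. On them, uniformly, $v\sim\kappa$, $|Z_{j+1}|\sim|Z_{j+1}(\tau)|$, and
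\begin{equation}\label{args}
\arg(Z_j/Z_{j+1})=\kappa\theta+o(\kappa),\qquad\arg(Z_j-NZ_{j+1})=\theta+o(\kappa).
\end{equation}
The last argument increases with $\theta$.
\end{lemma}

We record the consequences first, as they are used at level $j+1$ in the proof. The arcs are disjoint and fill a region $\Lambda_j$. Each meets $\R$ only at $\tau$, where $\theta=o(1)$, and enters the upper half-plane as $\theta$ increases. Put $W=Z_j-NZ_{j+1}$. On a distant arc, $\Re W$ is negative at both ends and positive on a subarc containing $\tau$. This subarc lies in $\Omega_j(N)$.

For large $R$, let $H_j(N)$ be the component of $\Lambda_j\cap\{\Re W>R\}$ containing the large reals. Then $(H_j(N),W)$ is admissible, and
$$\Omega_j(N')\subset H_j(N),\qquad\overline{H_j(N)}\subset\Omega_j(N)$$
for large $N'$. The first inclusion holds because $\Omega_j(N')$ is connected and $\Re W>R$ on it.

\begin{proof}[Proof of Lemma~\ref{arcs}]
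For $j=m$ we have $v=1/2$, the arcs are circular, and the claims are immediate. Let $j<m$.

The primitive $\log(Z_j/Z_{j+1})$ of $v\,ds$ has real part tending to $+\infty$ and less than $\Re s$. Its imaginary part tends to $0$. Hence $\arg v\to0$ and $\lim v\le1$. Also $v_s/v\to0$, since otherwise $v=O(e^{-cs})$ would be integrable.

By l'H\^opital's rule, $r_s=o(v)$ for every quotient $r$ tending to $0$. We use this for
$$r=Z_{j+1}/Z_j,\qquad r=Z_{j+2}/Z_{j+1},\qquad r=1/Z_{j+1}.$$
The last choice gives $(1-v)/Z_{j+1}=o(v)$, hence $1/Z_{j+1}=o(v)$. These finitely many relations do not involve $N$, and they hold in $\Omega_{j+1}$. In them $Z_{j+1}$ and $Z_{j+2}$ stand for their $(j+1)$-extensions. By the remark after Lemma~\ref{spread}, at levels $>j$, these differ from the given functions by $o(1)$, which does not affect the claims.

Since $\db Z_j$ is negligible compared with $Z_j'$, the map $Z_j$ is a local diffeomorphism. Lift the circle $|Z_j|=|Z_j(\tau)|$, starting at $\tau$. As long as the lift stays in $H_{j+1}(N)$, with $N$ large, each of the above quotients $g$ satisfies $dg/d\theta=ig_s+O(e^{-c|Z_j|})$. Therefore $v\sim\kappa$, the function $\log(Z_j/Z_{j+1})$ changes by $i\kappa\theta+o(\kappa)$, and $dr/d\theta=o(\kappa)$. At $\tau$, the value of $\theta$ and the imaginary parts of this logarithm and of the $r$'s are $O(1/|Z_{j+1}|)=o(\kappa)$. This proves the estimates along the lift, and also gives
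$$|\arg(Z_{j+1}-NZ_{j+2})|=|(1-\kappa)\theta|+o(\kappa)\le\pi/2-\kappa$$
for $|\theta|\le\pi/2+\kappa/2$. Thus $\Re(Z_{j+1}-NZ_{j+2})\ge c\kappa|Z_{j+1}|\to\infty$, and the lift cannot reach $\partial H_{j+1}(N)$. Nor can it go to infinity, because $|Z_j|$ is constant on it. So it exists on the whole range of $\theta$.
\end{proof}

\begin{lemma}\label{spread}
Let $G$ be smooth, with $G=O(e^{C\Re Z_j})$ and $\db G=O(e^{-c|Z_j|})$ on $\Omega_j$, and $G=O(e^{-cZ_j})$ on $\R$. Then $G=O(e^{-c\Re Z_j/4})$ on $\Omega_j$.
\end{lemma}

\begin{proof}
On $H_j(N)$ choose holomorphic $\tilde Z_l=Z_l+O(1)$, $l=j,j+1$. Put $A=(C+c)N$. The function $G\exp(\frac c2\tilde Z_j-A\tilde Z_{j+1})$ is bounded on the boundary, and hence everywhere by Lemma~\ref{PL}(i). Now restrict to $\Omega_j(N')$ with $N'$ large.
\end{proof}

In particular, a $j$-extension and a $(j+1)$-extension of the same germ differ by $O(e^{-c\Re Z_j})$ on $\Omega_j$. This is negligible compared with every $(j+1)$-monomial. By iteration, any $j$-extension of $Z_l$, $l\ge j$, equals $Z_l+o(1)$.

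\subsection{Propagation of flatness}

\begin{lemma}\label{step}
Every $(j+1)$-flat $f\in K_{j+1}$ is $j$-flat.
\end{lemma}

\begin{proof}
We may assume $j<m$. Write $U=Z_j$ and $Z=Z_{j+1}$. Let $F_j$ and $F_{j+1}$ be extensions of $f$ at these two levels. They are bounded, by (T$_{j+1}$) and the last remark.

\emph{Step 1.} Using (E2), we show that
\begin{equation}\label{inter}
f=O\bigl(\exp(-n|U|^{19/20}|Z|^{1/20})\bigr)\quad\text{on $\R$, for all }n.
\end{equation}
Here we work on the arcs of $\Lambda_{j+1}$ inside $\Omega_{j+1}$. If $g$ is an invertible quotient and $\log g/\log Z\to\rho<\infty$ on $\R$, then $(g'/g)/(Z'/Z)\to\rho$ in $\Omega_{j+1}$. Hence, along the arcs,
\begin{equation}\label{power}
g\sim g(\tau)e^{i\rho\theta}.
\end{equation}

Suppose first that $\log U/\log Z$ is bounded on $\R$. Then $|U/Z|$ is asymptotically constant on the arcs. On $\R$ it increases, with bounded logarithmic derivative with respect to $\log|Z|$. So Lemma~\ref{PL}(ii) applies to $F_{j+1}$ on $H_{j+1}(N)$ with $Q=c|U|$ and $\mu\ge c|U/Z|(t)$. We get $f=O(e^{-c|U|})$, which implies \eqref{inter}.

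Otherwise fix a large $p$. Then $|U|\ge|Z|^{p+1}$ on $\Omega_{j+1}$, and the same lemma gives $f=O(e^{-c|Z|^{p+1}})$. This allows us to apply it a second time, with $W=Z^p$ on the set $\{|\theta|<\pi/2p,\ \Re Z^p>R\}$.

Let $\nu_k>0$, $j<k\le m$, be the first non-zero exponent in the leading monomial of $U$. Formula \eqref{power} holds for $g=Z_k$ with $0\le\rho\le1$, so $\log|U|\sim\nu_k\Re Z_k$ on our set. Where $\Re W\ge\frac12\Re W(t)$ we have $|Z(\tau)|\ge(2^{-1/p}-o(1))|Z(t)|$. Since $\rho\le1$, the same inequality holds for $Z_k$. Therefore
$$\log|U|\ge\bigl(2^{-1/p}\cos(\pi/2p)-o(1)\bigr)\log|U(t)|$$
at such points. As $\log|W|=o(\log|U|)$, for large $p$ we get $\mu\ge|U(t)|^{0.99}$. Again \eqref{inter} follows.

\emph{Step 2.} We now use (E3) and the arcs of $\Lambda_j$. Taking the $(j+1)$-extensions of $Z$ and $v$, put
$$\Psi=U\,(Z/U)^{1/20}e^{-i\pi v/20}.$$
Then $\db\Psi=O(e^{-c|U|})$, and by Lemma~\ref{arcs}
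$$|\Psi|\sim|U(\tau)|^{19/20}|Z(\tau)|^{1/20},\qquad\arg\Psi=\theta-\frac{\kappa(\theta+\pi)}{20}+o(\kappa).$$
This argument exceeds $\pi/2$ at the upper end of the arc, and is less than $-\pi/2$ for $\theta\le-\pi/2+\kappa/20$. So $H=\Lambda_j\cap\{\Re\Psi>R\}$ and $\Psi$ form an admissible pair for large $R$.

Given $N$, take $R$ large. The upper half of $H$ lies in $\Sigma_{j+1}(N)$, because $\pi/2+1/2<2\pi/3$. The lower half lies in $\Omega_j(N)$, by \eqref{args}. Let $G=F_{j+1}$ on the upper half and $G=F_j$ on the lower half. The two functions agree on $\R$, so $G$ is bounded and locally Lipschitz. For every $n$ we have $\db G=O(e^{-n|U|})$: in the upper half by (E3), and in the lower half by (E2) and (S1).

By \eqref{inter}, Lemma~\ref{PL}(ii) applies with $Q=n|U|$. Both $|Z|$ and $|U/Z|$ increase on $\R$. Hence $|\Psi(\tau)|\ge c|\Psi(t)|$ implies $|U/Z|(\tau)\ge c'|U/Z|(t)$, and so $\mu\ge cn|U/\Psi|(t)$ with $c$ independent of $n$. Thus $f=O(e^{-cn|U|})$ for all $n$.
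\end{proof}

\subsection{Proof of Theorem \ref{lead}}

We complete the induction by proving (T$_j$). Let $F$ and $\hat Z=Z_j+o(1)$ be $j$-extensions of $f\in K_j$ and of $Z_j$. By Lemma~\ref{step}, the $(j+1)$-flat coefficients can be removed from \eqref{exp}. If none remains, $f$ is $j$-flat, and we apply Lemma~\ref{spread} to $Fe^{n\hat Z}$. Otherwise let $f_\nu$ be the first remaining coefficient and $F_\nu$ its $(j+1)$-extension. Lemma~\ref{spread} gives
$$Fe^{\nu\hat Z}-F_\nu=O(e^{-c\Re Z_j})\quad\text{on }\Omega_j,$$
and (T$_j$) follows from (T$_{j+1}$).

Finally, a $j$-flat element of $K_j$ is $1$-flat, by repeated use of Lemma~\ref{step}. Its $1$-extension is bounded and holomorphic, so the element is zero by Lemma~\ref{PL}(ii). \qed

\section{Substitution and enlargement of the scale}\label{s5}

Write $K=K_1$. By the remark after Lemma~\ref{spread}, the $i$-monomials belong to $K_i$. By Theorem~\ref{lead}, the coefficients in \eqref{exp} are unique. Hence:
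\begin{itemize}
\item[($*$)] A germ belongs to $K_i$ if it has $j$-extensions for all $j\le i$ and if, for every $n$, it differs on $\R$ from an element of $K_i$ by $O(e^{-nZ_i})$.
\end{itemize}

\begin{lemma}\label{analytic}
If $f\in K_i$ tends to $0$ and $\phi$ is holomorphic at $0$, then $\phi(f)\in K_i$. In particular $K_i$ is a differential field.
\end{lemma}

\begin{proof}
This is clear for $i=m+1$, and we descend on $i$. Extensions $F$ of $f$ tend to $0$, so the $\phi(F)$ are extensions of $\phi(f)$. We have $f=f_0+O(e^{-cZ_i})$ with $f_0\in K_{i+1}$. By induction, the partial sums of $\sum\phi^{(r)}(f_0)(f-f_0)^r/r!$ lie in $K_i$, and ($*$) applies. To invert a non-zero element, write it as $b\m(1+f)$.
\end{proof}

A scale can be \emph{enlarged} in two ways, each of which embeds the old field $K$ into the new one.

(a) Substitute $t=e^{t_1}$ and append $e^{t_1/2}$ and $t_1$ to the scale. For $j\le m$, the exponential maps the new $\Omega_j,\Sigma_j$ injectively into the old ones. Derivatives change by powers of $t$, so (E1)--(E3) persist. The old Puiseux series become convergent series in exponentials of $t_1$. Afterwards, the leading monomials of old elements contain no power of the new variable.

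(b) Let $Y\in K_j$, $j\le m$, satisfy $\Re Y\to+\infty$, $\Im Y\to0$ and $Z_j\ll Y\ll Z_{j-1}$, with no upper bound if $j=1$. Insert a $j$-extension of $Y$ before $Z_j$. Theorem~\ref{lead} gives (S1). The domains at the levels before $Y$ shrink, and the others are unchanged. The restriction of an old $j$-extension is an extension at the level of $Y$. It also remains an extension at the level of $Z_j$, because $e^{-c|Z_{j-1}|}=O(e^{-n|Y|})$ on $\Omega_j$. Hence each old ring is contained in the corresponding new one, and (S2) holds.

\begin{lemma}\label{explog}
Let $w\in K$. If $w\ne0$, then $\log w\in K$ after enlargement. If $\Im w\to0$, then after enlargement $w=\sum_{l\le m}c_lZ_l+O(1)$ with real $c_l$, and $e^w\in K$.
\end{lemma}

\begin{proof}
The first claim follows from (a) and Lemma~\ref{analytic}.

For the second, first apply (a). If $w\sim c_lZ_l$ for some $l$, then $c_l$ is real; subtract this term and repeat. The index $l$ increases, so the process stops. The remainders lie in the field we had before (a), whose unbounded elements are $\gg Z_m$. Thus the final remainder $r$ is bounded, or $Z_j\ll r\ll Z_{j-1}$ for some $j\le m$.

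In the latter case we truncate $r$. For $i=1,\dots,j-1$ in turn, its expansion \eqref{exp} starts with $\nu=0$, and we replace $r$ by the coefficient $r_0\in K_{i+1}$. This changes $r$ by $o(1)$. We obtain $r=\pm Y+o(1)$ with $Y$ as in (b), and we insert $Y$. Now $e^w$ is a monomial times the exponential of a bounded element, and Lemma~\ref{analytic} applies.
\end{proof}

We next introduce the functions produced by saddles and saddle-nodes. Put
$$D_C=\{w:\Re w>C\log(2+|w|)\}.$$
A \emph{Dulac expansion} is an asymptotic expansion $\sum p_\nu(w)e^{-\nu w}$ on $\R$, with polynomials $p_\nu$ and with finitely many real exponents below any bound. Suppose that the function expanded is holomorphic and $O(e^{C\Re w})$ in a half-strip around $\R$. Then, by the two-constants theorem, the expansion holds in every narrower half-strip, and can be differentiated.

\begin{definition}
The class $\cR$ consists of the functions which are holomorphic and $O(e^{C\Re w})$ on some $D_C$ and have a Dulac expansion.

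The class $\cL$ consists of the functions $g$ for which there are $C$ and angles $-\pi/3<\theta_-<-\pi/8$, $2\pi/3<\theta_+<\pi$ such that
\begin{itemize}
\item[(L1)] $g$ is holomorphic and $O(|w|^C)$ on $D_C\cup\{\theta_-<\arg w<\theta_+,\ |w|>C\}$;
\item[(L2)] there is a smooth $\tilde g(\sigma)$ on $D_C$, equal to $g(e^\sigma)$ for $\theta_-<\Im\sigma<\theta_+$, with $\partial^\beta\tilde g=O(|e^\sigma|^{C_\beta})$ and $\partial^\beta\db\tilde g=O(\exp(-c_\beta|e^\sigma|))$, $c_\beta>0$, for all $\beta$;
\item[(L3)] $g(e^\sigma)$ has a Dulac expansion in $\sigma$.
\end{itemize}
\end{definition}

Both classes are differential rings.

\begin{proposition}\label{subst}
Let $w\in K$, $\Re w\to+\infty$, $\Im w\to0$. After enlargement, $g(w)\in K$ for all $g\in\cR\cup\cL$.
\end{proposition}

\begin{proof}
By Lemma~\ref{explog} and (a) we may assume that
\begin{equation}\label{lin}
w=\sum_{l=k}^mc_lZ_l+O(1),\qquad\log w=\sum_{l=q}^m\nu_lZ_l+O(1),
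\end{equation}
with real coefficients, $c_k,\nu_q>0$ and $k<q$. Put $i_0=k$ for the class $\cR$, and $i_0=q$ for $\cL$. We show by descending induction on $i\le i_0$ that $g(w)\in K_i$ for all $g$ in the class and all $w\in K_i$ satisfying \eqref{lin}.

\emph{Extensions.} Let $\hat w$ be a $j$-extension of $w$, $j\le i$. Note that $\log|Z_l|=O(\Re Z_{l+1})$ on $\Omega_{l+1}$, by (E1).

If $j\le k$, the first relation in \eqref{lin} holds for $\hat w$ on $\Omega_j$, by Theorem~\ref{lead}. So $\hat w$ maps $\Omega_j(N)$ into any prescribed $D_C$ when $N$ is large, and $g(\hat w)$ is a $j$-extension.

If $k<j\le q$, then $g\in\cL$. The second relation shows in the same way that $\tilde g(\log\hat w)$ is defined on $\Omega_j$. It satisfies (E1). The terms of its $\db$-derivative involving $\db\hat w$ satisfy (E2) and (E3). Those involving $\db\tilde g$ are $O(e^{-c|\hat w|})$. For $j>k+1$ this suffices, since $\hat w/Z_{j-1}\to\infty$ in $\Omega_j$. For $j=k+1$ we have $\hat w\sim c_kZ_{j-1}$, which gives (E2). In this case $\Im\log\hat w\in(\theta_-,\theta_+)$ on the connected set $\Sigma_j$, so these terms vanish there, which gives (E3).

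\emph{Approximation.} For $i=i_0$ we use the Dulac expansion. Its terms $p(w)e^{-\nu w}$, respectively $p(\log w)w^{-\nu}$, belong to $K_{i_0}$ by \eqref{lin} and Lemma~\ref{analytic}. So ($*$) applies.

For $i<i_0$ we have $w=w_0+O(e^{-cZ_i})$, where $w_0\in K_{i+1}$ also satisfies \eqref{lin}. By induction all $g^{(r)}(w_0)$ lie in $K_{i+1}$. On the segment $[w_0,w]$ each $g^{(r)}$ is $O(e^{\varepsilon Z_i})$ for all $\varepsilon>0$. So the Taylor sums at $w_0$ give the approximations required in ($*$).
\end{proof}

\section{Non-oscillation of the return map}\label{s6}

Fix a bound for $|\alpha|$. We cut $\Gamma$ by analytic transversals into short regular arcs and passages near the vertices. The transversals near the vertices are chosen below. Each piece has a transition map $T(z,\lambda)=\sum T_\alpha(z)\lambda^\alpha$.

\begin{proposition}\label{trans}
If $z\in K$ is positive and tends to $0$, then after enlargement all the $T_\alpha(z)$ under consideration belong to $K$.
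\end{proposition}

\begin{proof}[Proof of Theorem~\ref{hardy}]
Applying $(1/z')\,d/dt$, we see that all $T_\alpha^{(r)}(z)$ belong to $K$ as well. Start with the scale $(t)$ and $z=1/t$. Go once around $\Gamma$, taking $T_0(z)$ as the next value of $z$. By the chain rule, all $P_\alpha^{(r)}(1/t)$ under consideration lie in one field $K$. By Theorem~\ref{lead}, a non-zero element of $K$ has no large real zeros.
\end{proof}

It remains to prove Proposition~\ref{trans}. On a regular arc take flow-box coordinates in which the arc lies in $\{y=0\}$ and the transversals are level sets of $x$. The deformed equation is $dy/dx=\sum_{\alpha\neq0}g_\alpha\lambda^\alpha$, where the $g_\alpha$ have poles only on $y=0$. The $T_\alpha$ are therefore meromorphic, and Lemma~\ref{analytic} applies.

\subsection{Passage near a saddle}

Straighten the separatrices, linearize along each of them, and rescale. The foliation is then generated by
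$$L=x\partial_x+g_0\,y\partial_y,\qquad g_0=-\rho(1+xyA(x,y)),\quad\rho>0,$$
and the passage goes from $(z,1)$ to $\{x=1\}$. Let $\mathcal O$ be the ring of functions holomorphic for $|x|,|y|<3$, and put $B=\mathcal O[1/xy,\log x]$. We may assume that $A\in\mathcal O$ and that the deformed equation is $d\log y/d\log x=\sum g_\alpha\lambda^\alpha$ with $g_\alpha\in B$. By Lemma~\ref{explog} and Proposition~\ref{subst}, it suffices to show that $T_\alpha(e^{-\zeta})\in\cR$.

For $f\in B$ and any $n$ there is $\phi\in B$ with
\begin{equation}\label{coh}
L\phi-f\in(xy)^n\mathcal O[\log x].
\end{equation}
Indeed, the linear part of $L$ multiplies $x^ay^b$ by $a-\rho b$, while the rest of $L$ raises the order in $xy$. For fixed $\min(a,b)$, the numbers $|a-\rho b|$ tend to infinity. So we can solve order by order in $xy$ by convergent series, descending in the powers of $\log x$. A resonant monomial costs one more power of $\log x$.

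For $\zeta\in D_C$ follow the unperturbed leaf from $(e^{-\zeta},1)$ over the path $x=e^{-(1-\xi)\zeta}$, $0\le\xi\le1$. If $C$ is large, a continuity argument gives
$$xy=O(e^{-c\Re\zeta}),\qquad\log y=-\rho\xi\zeta+O(|\zeta|e^{-c\Re\zeta}),$$
so the leaf stays in $|x|,|y|\le2$.

Let $\mathcal A$ be the ring of continuous functions of $(\zeta,\xi)$ with the following two properties. They are holomorphic in $\zeta\in D_C$ and uniformly $O(e^{C'\Re\zeta})$ for some $C'$. For real $\zeta$ and every $n$ they are equal, up to a uniform error $O(e^{-n\zeta})$, to a finite sum of products $\phi(x,y)\psi(e^{-\zeta},1)$ with $\phi,\psi\in B$.

By \eqref{coh}, $\mathcal A$ is stable under integration along the leaf against $d\log x$. It contains $E^{\pm1}$, where $E=\exp\int y\partial_yg_0\,d\log x$, because the exponent is $O(|\zeta|e^{-c\Re\zeta})$. For $\alpha\ne0$ the Taylor coefficients $\eta_\alpha$ of $\log y$ vanish initially and satisfy
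$$d\eta_\alpha/d\log x=(y\partial_yg_0)\eta_\alpha+Q_\alpha,$$
where $Q_\alpha$ is a polynomial over $B$ in the coefficients of lower non-zero order. Hence $\eta_\alpha=E\int E^{-1}Q_\alpha\,d\log x\in\mathcal A$ by induction.

By Dulac's classical result \cite{D}, \cite[\S24]{IY}, the exit value $T_0(e^{-\zeta})\sim e^{-\rho\zeta}$ has a Dulac expansion. So the value at $\xi=1$ of any element of $\mathcal A$ belongs to $\cR$. This proves the claim for saddles.

\subsection{Passage near a saddle-node}

In Dulac's real analytic coordinates \cite{D,MR} the foliation is
$$x^{k+1}\,dy/dx=-y(1+ax^k)+x^{k+1}A(x,y).$$
The hyperbolic sector lies in $x>0$ and is bounded by the positive $y$-axis and a center manifold. Put $w=1/(kx^k)-a\log x$ and $\sigma=\log w$. Then $xe^{\sigma/k}$ is an invertible convergent series in $e^{-\sigma}$ and $\sigma e^{-\sigma}$. So $x^{\pm1}\in\cL$, as functions of $w$.

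We use the sectorial normalization theorem in the following form.

\begin{theorem}[Hukuhara--Kimura--Matuda, Martinet--Ramis \cite{MR}]
There are a formal series $\hat U=y+\sum_{n\ge1}U_n(y)x^n$ and functions $U^\pm(x,y)$ with the following properties. On each closed subsector of $-\pi/2<\pm\arg w<3\pi/2$, for small $|x|$ and $|y|$, the function $U^\pm$ is holomorphic and has $\hat U$ as a Gevrey expansion of order $1/k$ in $x$, uniformly in $y$. The substitution $u=U^\pm$ transforms the equation into $du/dw=u$. For $|\arg w|<\pi/2$,
\begin{equation}\label{stokes}
e^{-w}U^+=\psi(e^{-w}U^-),
\end{equation}
where $\psi$ is a holomorphic germ at $0$, tangent to the identity.
\end{theorem}

Let $\cL\{y\}$ denote the class $\cL$ with a holomorphic parameter $y$ in a disc about $0$, all conditions being uniform in $y$. Let $\chi$ be a smooth function on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1]$.

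We claim that $U=U^+$, as a function of $(w,y)$, belongs to $\cL\{y\}$. Formula \eqref{stokes} continues it to the lower half of $D_C$, where it equals $U^-+O(e^{-\Re w})$. This gives (L1), and (L3) is clear. For (L2) consider
$$y+\sum_{n\ge1}U_n(y)x^n\chi(Cn|x|^k)$$
with $C$ large. By the Gevrey estimates its $n$-th term is $O(2^{-n})$, and the cut-off varies only when $n$ is comparable to $|w|$. So its $\db$-derivative is $O(e^{-c|w|})$, with all derivatives. The Gevrey remainder estimate gives the same bound for its difference from $U$ on $-\pi/3\le\Im\sigma\le\pi$. Patching the two functions by a cut-off in $\Im\sigma$ yields $\tilde U$.

Both $U$ and $\tilde U$ are $y+O(x)$. The class is preserved by substituting such a function for the holomorphic variable, and by solving $u=U$ for $y$. Indeed, one performs the operation on the function and on its smooth extension; the bounds follow from the chain rule, and the expansions from Taylor's formula. Similarly, for small $y_0>0$ the function
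$$V(w)=w-\log\bigl(U(w,y_0)/y_0\bigr)=w+O(x)$$
lies in $\cL$, and so does its inverse. Here (L1) follows from Rouch\'e's theorem on a slightly smaller domain, and (L3) by iteration. For (L2) we invert $\log\tilde V$, which differs from $\sigma$ by $O(e^{-\Re\sigma})$ with all derivatives.

\begin{lemma}\label{cohSN}
The operator $\partial_w+u\partial_u$ is surjective on $\cL\{u\}[1/u]$.
\end{lemma}

\begin{proof}
We treat separately the parts of the right-hand side $f$ of positive, negative and zero degree in $u$. In the first two cases put, for $w$ in the sector,
$$\phi(w,u)=-\int_0^{\infty e^{i\gamma}}f(w+\xi,ue^\xi)\,d\xi,$$
with $\gamma=2\pi/3$ and $\gamma=0$ respectively. The ray stays in the sector, $|w+\xi|\ge c|w|$ on it, and the integrand decays exponentially in $|\xi|$. So $\phi$ is a solution of polynomial growth. Taylor's formula in the first argument gives (L3), because $\partial_w^nf=O(|w|^{C-n})$ in smaller sectors.

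For (L2), replace the integrand by
$$\chi(C|\xi/w|)\,\tilde f\bigl(\sigma+\log(1+\xi/w),ue^\xi\bigr)$$
with $C$ large. The resulting integral has derivatives of polynomial growth in $|w|$. Its $\db$-derivative, and its difference from $\phi$ in a slightly smaller sector, are $O(e^{-c|w|})$ with all derivatives. We patch as before.

In degree zero, $\phi$ is a primitive of $f$, and (L3) follows by termwise integration. For (L2), integrate $e^\sigma\tilde f\,d\sigma$ along the vertical segment from $\Re\sigma$ to $\sigma$, with initial value $\phi(e^{\Re\sigma})$. The $\db$-derivative of the result is the integral of $e^\sigma\db\tilde f$ along this segment. On it $|w|$ is constant, and its length is at most a power of $|w|$. This gives the required bounds.

In all three cases we continue $\phi$ to $D_C$ by integrating the equation along vertical segments in $w$ starting on $\R$. Along the corresponding characteristics $|u|$ is constant, so the growth remains polynomial. This gives (L1).
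\end{proof}

In the variables $w$ and $\ell=\log u-w$, the deformed equation reads
$$d\ell/dw=\sum_{\alpha\ne0}g_\alpha(w,u)\lambda^\alpha,\qquad g_\alpha\in\cL\{u\}[1/u].$$
Indeed, the poles lie on $x=0$ and, if it is analytic, on the center manifold. On the latter $u=\mathrm{const}\cdot e^w$ is bounded as $w\to+\infty$, hence zero. So its equation is $u(1+O(x))=0$.

Start at a point $(w_1,u_1)$. For $\alpha\ne0$, the $w$-derivative of the Taylor coefficient $\ell_\alpha$ is a polynomial in the $(u\partial_u)^rg_\beta$ and the coefficients of lower non-zero order. By Lemma~\ref{cohSN} and induction, along the unperturbed leaf $\ell_\alpha$ is a finite sum
\begin{equation}\label{sum}
\ell_\alpha=\sum_i\phi_i(w,u)\,\psi_i(w_1,u_1),\qquad\phi_i,\psi_i\in\cL\{u\}[1/u].
\end{equation}

Only finitely many functions occur in \eqref{sum}. We now choose the transversals $\{y=y_0\}$ and $\{w=w_0\}$ within their domains. The real orbit through $(x_1,y_0)$, with $w_1=w(x_1)$, starts at $u_1=U(w_1,y_0)$. Along it $|u|$ decreases, and it reaches $\{w=w_0\}$ at
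$$u_0=y_0\,e^{w_0-V(w_1)}.$$
On that transversal $u_0$ is an invertible holomorphic function, vanishing at $0$, of the real coordinate $z_0$ centered on $\Gamma$.

We use Lemmas \ref{analytic} and \ref{explog} and Proposition~\ref{subst}, enlarging the scale as needed. Note that $\Im V(w_1)\to0$. If $x_1\in K$, then $w_1$, $V(w_1)$, $u_0$ and $z_0$ belong to $K$ in turn. If $z_0\in K$, then so do $u_0$, $V(w_1)$, $w_1$ and $x_1$, because $V^{-1}\in\cL$.

In both cases the factors in \eqref{sum}, taken at $w=w_0$, are meromorphic functions of $u_0$ or functions of $w_1$ of class $\cL$. So all Taylor coefficients of the transition from $x_1$ to $z_0$ lie in $K$. Those of the inverse transition are rational expressions in them and their derivatives with respect to $x_1$, so they lie in $K$ too. This covers both directions of passage, and completes the proofs of Proposition~\ref{trans} and of Theorems \ref{hardy} and \ref{main}. \qed

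\end{document}
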